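\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{obs}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
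\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title{The density of abelian varieties over finite fields\\ having maximal endomorphism ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $g\geq 2$, we find the proportion of principally polarised abelian varieties of dimension $g$ over $\F_q$ whose endomorphism ring is the ring of integers of a CM field. It is an Euler product, up to an error that saves a power of $q$ uniformly in the characteristic. The same holds for the maximality of $\Z[\pi,\bar\pi]$, and for Jacobians of curves of genus $2$ and $3$. Our sieve also proves the conjecture of Castryck, Folsom, Hubrechts and Sutherland on the cyclicity of genus $2$ Jacobians.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we compute how often an abelian variety over a large finite field has the largest possible ring of endomorphisms. Let $A$ be an abelian variety of dimension $g$ over a field $\F_q$ of characteristic $p$, let $\pi$ be its Frobenius endomorphism and let $\bar\pi=q/\pi$. Typically $K=\Q[\pi]$ is a CM field of degree $2g$, and then Tate's theorem gives
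\[
\Z[\pi,\bar\pi]\subset \End(A)\subset \cO_K.
\]
At a fixed prime $\ell$, the statistics of these inclusions are governed by the equidistribution of Frobenius. The problem is to treat all primes at once. The discriminant of $\Z[\pi,\bar\pi]$ has size about $q^{g^2}$, whereas equidistribution is only available for moduli up to a small power of $q$.

For elliptic curves, questions of this kind can be approached through Deuring's class number formula, as in \cite{Lenstra}. Vl\u{a}du\c{t} \cite{Vladut} found the probability that the group of points is cyclic, Gekeler \cite{Gekeler} studied further statistics of that group, and David and Jim\'enez Urroz \cite{DJ} determined, on average over $p$, how often the Frobenius discriminant is squarefree. In higher dimension, Achter \cite{Achter} treated the group of points at finitely many primes. Achter, Altu\u{g}, Garcia and Gordon \cite{AAGG} expressed the size of an isogeny class as a product of local densities, Howe \cite{Howe} estimated the number of its members with endomorphism ring $\Z[\pi,\bar\pi]$, and the distribution of the trace of Frobenius is the subject of the recent paper \cite{MY}. To our knowledge, for no $g\geq2$ has it been shown that $\End(A)$ is maximal for a positive proportion of $A$.

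We determine this proportion for every $g$. The main external input is the estimate of Bhargava, Shankar and Wang \cite{BSW} for monic polynomials whose discriminant has a large square factor, which they prove by lifting such polynomials to special orbits of symmetric matrices. We use it to show that few Weil polynomials are problematic, and we then show that few Weil polynomials can only account for few abelian varieties.

Fix $g\geq 2$. Let $\cA_g(q)$ be the set of isomorphism classes of principally polarised abelian varieties of dimension $g$ over $\F_q$, and let $\PP$ be the uniform probability measure on it. Write $\gamma^*$ for the adjoint of a $2g\times 2g$ matrix with respect to the standard alternating form, and set
\[
\Omega_\ell=\{\gamma\in M_{2g}(\Z_\ell)\mid \gamma\gamma^*=q\}\quad(\ell\neq p),\qquad
\Omega_p=\{\diag(q\,{}^tU^{-1},U)\mid U\in \GL_g(\Z_p)\}.
\]
The Haar measures of $\Sp_{2g}(\Z_\ell)$ and $\GL_g(\Z_p)$ induce a probability measure $\mu_\ell$ on each $\Omega_\ell$. For almost every $\gamma$, the algebra $\Q_\ell[\gamma]$ is \'etale of degree $2g$. Let $\rho_\ell$ be the probability that $\Q_\ell[\gamma]\cap M_{2g}(\Z_\ell)$ is its maximal order, and let $\sigma_\ell$ be the probability that $\Z_\ell[\gamma,\gamma^*]$ is.

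\begin{theorem}\label{theo:main}
There is a constant $\delta>0$ such that, for all prime powers $q$,
\begin{align*}
\PP\big(\End(A)\text{ is the ring of integers of a CM field of degree }2g\big)&=\prod_\ell\rho_\ell+O(q^{-\delta}),\\
\PP\big(\Z[\pi,\bar\pi]\text{ is the ring of integers of a CM field of degree }2g\big)&=\prod_\ell\sigma_\ell+O(q^{-\delta}).
\end{align*}
Both products are bounded below by a positive constant. All these constants depend only on $g$.
\end{theorem}

The theorem rests on a tail estimate. The characteristic polynomial of $\pi$ has the form $x^gh_A(x+q/x)$ for a monic $h_A\in\Z[X]$ of degree $g$. For any monic $h$ of degree $g$, put
\[
\Delta_+=\disc h,\qquad \Delta_-=h(2\sqrt q)\,h(-2\sqrt q),\qquad \Delta=\Delta_+\Delta_-.
\]
We say that a prime $\ell$ is \emph{bad} for $h$ if $\ell^2$ divides one of $\Delta_+$, $\Delta_-$ and $h(q+1)$, and \emph{good} otherwise. We apply the same notation and terminology to $A$ through $h_A$. Note that $h_A(q+1)=\#A(\F_q)$.

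\begin{theorem}\label{theo:tail}
There is a constant $\delta>0$ such that, for all $q$ and all $M\geq 1$,
\begin{align*}
\PP(\text{some prime }\ell>M\text{ is bad for }A)&\ll M^{-1}+q^{-\delta},\\
\PP\big(\Delta=0\text{ or }[\cO_K:\Z[\pi,\bar\pi]]>M\big)&\ll M^{-\delta}+q^{-\delta}.
\end{align*}
\end{theorem}

Section \ref{sec:prelim} collects the background. In Section \ref{sec:local} we bound the number of $\ell$-adic conjugacy classes with a given characteristic polynomial, uniformly in $\ell$. The non-ordinary varieties over prime fields need a separate argument here, because the non-ordinary locus has degree of order $p$ and so cannot be discarded on grounds of dimension. In Section \ref{sec:isogeny} we deduce a bound for the size of an isogeny class, and in Section \ref{sec:poly} we count the polynomials that have a large bad prime.

Theorems \ref{theo:main} and \ref{theo:tail} are proved in Section \ref{sec:final}. The sieve there applies to a general class of conditions imposed at all primes, and it has the following consequences for curves.

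\begin{theorem}\label{theo:curves}
\begin{enumerate}
\item For $g=2$ and $g=3$, Theorem \ref{theo:main} also holds for the Jacobian of a uniformly random isomorphism class of curves of genus $g$ over $\F_q$.
\item Let $p$ be odd and let $F\in\F_p[x]$ be a uniformly random squarefree sextic. The Jacobian of $y^2=F(x)$ has a cyclic group of $\F_p$-points with probability
\[
\prod_{\ell\mid p-1}\left(1-\frac{\ell^5-\ell-1}{\ell^2(\ell^2-1)(\ell^4-1)}\right)\prod_{\ell\nmid p-1}\left(1-\frac{1}{\ell(\ell-1)(\ell^2-1)}\right)+O(p^{-\delta}).
\]
\end{enumerate}
\end{theorem}

The second statement was conjectured, with error term $o(1)$, by Castryck, Folsom, Hubrechts and Sutherland \cite[\S 1.6]{CFHS}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d=g(g+1)/2$. The positive constants $C,c,\delta$ and all implied constants depend only on $g$, and on $\eps$ or $\kappa$ where these appear. The value of $\delta$ may decrease from one statement to the next.

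\subsection{Frobenius orders}

Let $h$ be a monic polynomial of degree $g$ over $\Z$ with $\Delta\neq0$. Put
\[
R^+=\Z[X]/(h),\qquad R=R^+[\pi]/(\pi^2-t\pi+q),
\]
where $t$ is the class of $X$. The ring $R$ has an involution given by $\bar\pi=t-\pi$, with fixed ring $R^+$. The element $\xi=\pi-\bar\pi$ satisfies $\xi^2=t^2-4q$, and the norms of $h'(t)$ and $\xi^2$ from $R^+$ to $\Z$ are $\pm\Delta_+$ and $\Delta_-$. Let $K^+\subset K$ be the \'etale algebras obtained by tensoring with $\Q$, and let $\cO^+\subset\cO$ be their maximal orders. A subscript $\ell$ denotes completion, and a superscript $1$ denotes the group of elements with $u\bar u=1$. If $h=h_A$, then $R=\Z[\pi,\bar\pi]$ and $K$ is a product of CM fields.

\begin{lemma}\label{lemma:index}
The index $[\cO:R]$ divides $\Delta$ and is divisible only by bad primes; the same is true for polynomials over $\Z_\ell$. Moreover,
\[
\frac{[\cO:R]}{[\cO^+:R^+]}=|\Delta|^{1/2}\left|\frac{d_{K^+}}{d_K}\right|^{1/2}.
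\]
\end{lemma}
\begin{proof}
The discriminants of $R^+$ and $R$ are $\Delta_+$ and $\Delta_-\Delta_+^2$, which gives the divisibility and the formula. If $\ell$ is good, then $R^+_\ell$ is maximal and the relative discriminant $(\xi^2)$ of $R_\ell$ over it is squarefree. Hence $R_\ell$ is maximal.
\end{proof}

\subsection{Tate modules}\label{subs:Tate}

Write $G_\ell=\Sp_{2g}(\Z_\ell)$ and $D(z)=\diag(zI_g,I_g)$, and let $\Xi_\ell=G_\ell D(q)G_\ell$. Thus $\Omega_\ell\subset\Xi_\ell$, with equality for $\ell\neq p$. If $\gamma=k_1D(z)k_2$ with $k_1,k_2$ symplectic, then the characteristic polynomial of $\gamma$ is $x^gh_\gamma(x+z/x)$ for a unique monic $h_\gamma$ of degree $g$. The coefficients of $h_\gamma$ are integer polynomials in $z$ and the entries of $\gamma$.

Let $A\in\cA_g(q)$. For $\ell\neq p$, fix a generator of $\Z_\ell(1)$. The Tate module $T_\ell A$ then carries a perfect alternating form, and $\pi$ defines a $G_\ell$-conjugacy class $\gamma_\ell(A)$ in $\Omega_\ell$. We define $T_pA$ in two cases.
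\begin{itemize}
\item Suppose that $A$ is ordinary, that is, $p\nmid h_A(0)$. Let $T_pA$ be the direct sum of the cocharacter module of the multiplicative part of $A[p^\infty]$ and the Tate module of its \'etale part. The polarisation puts the two summands in duality, so $\pi$ defines a $\GL_g(\Z_p)$-conjugacy class $\gamma_p(A)$ in $\Omega_p$.
\item Suppose that $A$ is not ordinary and that $q=p$ is odd. Let $T_pA$ be the covariant Dieudonn\'e module. It is a symplectic $\Z_p$-module of rank $2g$ on which $\pi\pi^*=p$, so the matrix of $\pi$ lies in $\Xi_p$ by the Cartan decomposition.
\end{itemize}
In both cases, Tate's theorem \cite{Tate,WM} says that for all primes $\ell$, including $p$, and all $B$ isogenous to $A$,
\begin{equation}\label{eq:Tate}
\Hom(A,B)\otimes\Z_\ell=\Hom_{\Z_\ell[\pi,\bar\pi]}(T_\ell A,T_\ell B).
\end{equation}
If $\Delta\neq0$, then $T_\ell A\otimes\Q$ is free of rank one over $K_\ell$, and $\End(A)\otimes\Z_\ell=K_\ell\cap\End(T_\ell A)$.

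\subsection{Counting points in fibres}

A morphism of smooth varieties in characteristic zero is \emph{(FRS)} if it is flat and its fibres are reduced with rational singularities. It is \emph{jet-flat} if it induces flat morphisms on all jet schemes. By a theorem of Musta\c{t}\u{a} \cite{Mustata}, the first property implies the second; see \cite[\S 2]{CGH}. We use the following result of Cluckers, Glazer and Hendel, which builds on work of Aizenbud and Avni \cite{AA}.

\begin{theorem}[{\cite[Theorem A and \S 4]{CGH}}]\label{theo:CGH}
Let $\varphi\colon X\to Y$ be a dominant morphism of $\Z$-schemes of finite type, with $X_\Q$ and $Y_\Q$ smooth and geometrically irreducible. Let $s=\dim X_\Q-\dim Y_\Q$. There is a constant $C$, depending on $\varphi$, such that every fibre of $X(\Z/\ell^m)\to Y(\Z/\ell^m)$ has
\begin{enumerate}
\item at most $C\ell^{ms}$ elements, if $\varphi_\Q$ is (FRS);
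\item at most $Cm^C\ell^{ms}$ elements, if $\varphi_\Q$ is jet-flat and $\ell>C$.
\end{enumerate}
\end{theorem}

\section{Local estimates}\label{sec:local}

\subsection{The distribution of $h_\gamma$}

Write $k\in\Sp_{2g}$ in $g\times g$ blocks $k_{ij}$, and consider the morphism
\[
\Phi\colon\Sp_{2g}\times\A^1\to\A^g\times\A^1,\qquad (k,z)\mapsto(h_{kD(z)},z).
\]
For $z=0$, the polynomial $h_{kD(z)}$ is the characteristic polynomial of $k_{22}$.

\begin{lemma}\label{lemma:Phi}
The morphism $\Phi_\Q$ is jet-flat. It is (FRS) on the open set where $z\neq0$ or $\det k_{22}\neq0$.
\end{lemma}
\begin{proof}
We work over $\C$. For $G=\Sp_{2g}$ or $\GL_g$, the non-empty fibres of the characteristic polynomial map are reduced of codimension $g$, and each is a homogeneous bundle whose fibre is the unipotent variety of a reductive group \cite{Steinberg}. They therefore have rational singularities \cite{Hesselink}. For $z\neq0$, scaling by $z^{-1/2}$ identifies a fibre of $\Phi$ with such a fibre for $\Sp_{2g}$. On the other hand, the open set $\det k_{22}\neq0$ of $\Sp_{2g}$ is isomorphic to $\GL_g\times\A^{2d}$, with first projection $k_{22}$. So on the stated open set all fibres have rational singularities and dimension $2g^2$. As source and target are smooth, flatness follows, and this proves the second assertion.

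For the first, we must show that the fibres of the map on $j$-jets have dimension at most $2g^2(j+1)$. Rescaling the jet parameter contracts every jet to a constant one. By semicontinuity of fibre dimension, it is then enough to bound the dimensions of the jet schemes of the fibres of $\Phi$, and only the fibres with $z=0$ remain.

Right multiplication by a lower block-unipotent matrix preserves $k_{22}$ and replaces $k_{21}$ by $k_{21}+k_{22}S_0$, with $S_0$ symmetric. At any given point this is invertible for some $S_0$, so we may restrict to the open set $\det k_{21}\neq0$. There we have coordinates
\[
k=\begin{pmatrix}1&S'\\0&1\end{pmatrix}\begin{pmatrix}0&-{}^tB^{-1}\\B&0\end{pmatrix}\begin{pmatrix}1&S\\0&1\end{pmatrix},\qquad k_{22}=BS,
\]
with $B\in\GL_g$ and $S,S'$ symmetric. The fibre is defined by equations $e_i=c_i$ for $1\leq i\leq g$, where the $c_i$ are constants and
\[
e_i=\sum_{|I|=|J|=i}\det B_{I,J}\det S_{J,I}.
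\]
We degenerate these equations to squarefree monomials, in the spirit of \cite{Knutson}. For a large integer $L$, give $B_{ab}$ the weight $L^2+L(a-b)-(a-b)^2$, give $S_{ab}$ the weight $L^2-(a-b)^2$, and give the entries of $S'$ weight $1$. A term of $e_i$ of maximal weight must maximise $\sum I-\sum J$, so it has $I=\{g-i+1,\dots,g\}$ and $J=\{1,\dots,i\}$. For any bijection $J\to I$ the differences add up to $i(g-i)$, and the sum of their squares is minimal only when all of them equal $g-i$. Hence $e_i$ has a unique term of maximal weight, namely
\[
M_i=\prod_{b=1}^{i}B_{b+g-i,\,b}\,S_{b,\,b+g-i}.
\]
The monomials $M_1,\dots,M_g$ are squarefree and involve disjoint sets of variables.

Give each jet coordinate the weight of the underlying variable, and drop the condition $\det B\neq0$. The top-weight parts of the jet equations of $e_i=c_i$ are the jet equations of $M_i=0$. Since the weights are positive, passing to top-weight parts cannot decrease the dimension of the zero set. A product of distinct variables vanishes to order $j+1$ on a finite union of linear spaces of jets of codimension $j+1$. So the jet scheme has codimension at least $g(j+1)$, as required.
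\end{proof}

\begin{prop}\label{prop:density}
Let $h$ be monic of degree $g$ over $\Z_\ell$, let $m\geq1$, and let $k\in G_\ell$ be Haar-random. The probability that $h_{kD(q)}\equiv h\pmod{\ell^m}$ is $O(\ell^{-gm})$ if $\ell\neq p$ or $\ell\nmid h(0)$. It is $O(m^C\ell^{-gm})$ whenever $\ell>C$.
\end{prop}
\begin{proof}
We have $\#\Sp_{2g}(\Z/\ell^m)\gg\ell^{m(2g^2+g)}$. In the first case every solution $(k,q)$ lies in the open set of Lemma \ref{lemma:Phi}. Both claims now follow from that lemma and Theorem \ref{theo:CGH}.
\end{proof}

Put $\Theta=\Delta\cdot h(q+1)$. Define a multiplicative function $\beta$ by $\beta(\ell)=0$ and
\[
\beta(\ell^e)=\mu_\ell\{\gamma\in\Omega_\ell\mid \ell\text{ is bad for }h_\gamma\text{ and }\ell^e\text{ divides }\Theta(h_\gamma)\}\qquad(e\geq2).
\]
In particular, $\beta(\ell^2)$ is the local probability that $\ell$ is bad.

\begin{lemma}\label{lemma:beta}
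We have $\beta(\ell^e)\ll\min(\ell^{-2},\ell^{-e/(g+2)})$ and $\sum_{m>M}\beta(m)\ll M^{-\theta}$, where $\theta=1/(8g+16)$.
\end{lemma}
\begin{proof}
The law of $h_\gamma$ under $\mu_\ell$ has density $O(1)$ on $\Z_\ell^g$. For $\ell\neq p$ this is Proposition \ref{prop:density}. For $\ell=p$, the polynomial $h_\gamma$ is the characteristic polynomial of $U+qU^{-1}$. The map $U\mapsto U+qU^{-1}$ is an isometry of $\GL_g(\Z_p)$ onto itself, so it preserves Haar measure, and Theorem \ref{theo:CGH}(1) applies to $\GL_g\to\A^g$.

We may therefore count polynomials. The conditions $\ell^2\mid\Delta_+$ and $\ell^2\mid h(q+1)$ have density $O(\ell^{-2})$; see \cite[\S1]{BSW} for the first. If $h\equiv u+vX\pmod{X^2-4q}$, then $\Delta_-=u^2-4qv^2$, so $\ell^2\mid\Delta_-$ has density at most $3\ell^{-2}$ for $\ell\nmid2q$. On $\Omega_p$ the quantity $\Delta_-$ is a unit, and for $\ell=2$ there is nothing to prove. Thus $\beta(\ell^e)\ll\ell^{-2}$.

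As a polynomial in $h(0)$, the quantity $\Theta$ has degree $g+2$ and leading coefficient $\pm g^g$. If $\ell^e\mid\Theta$, then $h(0)$ is within $O(\ell^{-e/(g+2)})$ of one of its roots, which gives the second bound. Interpolating between the two bounds, $\beta(\ell^e)\ll\ell^{-3/2-2\theta e}$. Hence $\sum_m\beta(m)m^\theta=\prod_\ell(1+O(\ell^{-3/2}))\ll1$, and the last claim follows.
\end{proof}

\subsection{Counting conjugacy classes}

Let $h\in\Z[X]$ be monic of degree $g$ with $\Delta\neq0$. Let $\gamma_1,\gamma_2,\dots$ represent the $G_\ell$-conjugacy classes of those $\gamma\in\Xi_\ell$ with $h_\gamma=h$. Sending $\pi$ to $\gamma_i$ identifies $K_\ell^1$ with the centraliser of $\gamma_i$ in $\Sp_{2g}(\Q_\ell)$, and an open subgroup $Z_i\subset\cO_\ell^1$ with its centraliser in $G_\ell$. Put
\[
N_\ell(h)=\sum_i[\cO_\ell^1:Z_i].
\]
The next proposition is a form of Harish-Chandra's bound for normalised orbital integrals \cite{HC} in which the dependence on $\ell$ is controlled.

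\begin{prop}\label{prop:local}
If $\ell\nmid\Delta$, then $N_\ell(h)\leq1$. If $\ell\neq p$, or $\ell\nmid h(0)$, or $\ell>C$, then
\[
N_\ell(h)\ll(v_\ell(\Delta)+1)^C\,\frac{[\cO_\ell:R_\ell]}{[\cO_\ell^+:R_\ell^+]}.
\]
\end{prop}
\begin{proof}
If $\ell\nmid\Delta$, then $R_\ell$ is \'etale and $\Z_\ell^{2g}$ is free of rank one over it. Two perfect alternating forms on $R_\ell$ whose adjoint is the given involution differ by a unit of $R_\ell^+$, and every such unit is a norm. So there is at most one class, and its centraliser is $\cO^1_\ell$.

In general, put $m=v_\ell(\Delta)+1$ and $W=\{w/\bar w\mid w\in1+\ell^mR_\ell\}$. This is a subgroup of every $Z_i$. We estimate in two ways the volume swept out by the conjugates of the sets $\gamma_iW$.

\emph{The index of $W$.} By Hilbert's Theorem 90, the elements $w/\bar w$ with $w\in\cO_\ell^\times$ form a subgroup of index at most $2^g$ in $\cO_\ell^1$. The units of $\cO_\ell^+$ occupy a proportion at least $2^{-g}$ of its additive measure. Hence
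\begin{equation}\label{eq:W}
[\cO_\ell^1:W]\leq2^g\,\frac{[\cO_\ell^\times:1+\ell^mR_\ell]}{[(\cO_\ell^{+})^\times:1+\ell^mR_\ell^+]}\leq4^g\ell^{gm}\,\frac{[\cO_\ell:R_\ell]}{[\cO_\ell^+:R_\ell^+]}.
\end{equation}

\emph{The polynomials of $\gamma_iW$.} Let $u=w/\bar w$ with $w=1+\ell^m(a+b\pi)$ and $a,b\in R_\ell^+$. Then $u\equiv1+\ell^mb\xi$ modulo $\ell^{2m}R_\ell$. The polynomial $\tilde h=h_{\gamma_iu}$ is the characteristic polynomial on $R_\ell^+$ of
\[
\tilde t=\pi u+\bar\pi\bar u\equiv t+\ell^mb\xi^2\pmod{\ell^{2m}R_\ell^+}.
\]
In particular $\tilde h\equiv h\pmod{\ell^m}$, so $|\Delta(\tilde h)|_\ell=|\Delta|_\ell$. Expanding $\tilde h(\tilde t)=0$ around $t$ gives
\[
(\tilde h-h)(t)\equiv-\ell^mb\xi^2h'(t)\pmod{\ell^{2m}R_\ell^+}.
\]
The element $\xi^2h'(t)$ has norm $\pm\Delta$. So the lattice $\Lambda=\ell^m\xi^2h'(t)R_\ell^+$ contains $\ell^{2m}R_\ell^+$ and has index $\ell^{gm}|\Delta|_\ell^{-1}$ in $R_\ell^+$. Identifying $R_\ell^+$ with the polynomials of degree less than $g$, we have shown that $\tilde h\in h+\Lambda$.

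\emph{Comparison of volumes.} Normalise the Haar measure of $\Sp_{2g}(\Q_\ell)$ by $\vol G_\ell=1$, and translate it to the coset containing $\Xi_\ell$. The volume of $\Xi_\ell$ is the index in $G_\ell$ of a Siegel congruence subgroup of level $q$, so it is $O(|q|_\ell^{-d})$. Since $k_1D(q)k_2$ is conjugate to $k_2k_1D(q)$, Proposition \ref{prop:density} applied to the classes modulo $\ell^{2m}$ in $h+\Lambda$ yields
\begin{equation}\label{eq:upper}
\vol\{\gamma\in\Xi_\ell\mid h_\gamma\in h+\Lambda\}\ll m^C\ell^{-gm}|\Delta/q^d|_\ell.
\end{equation}
The map $\coprod_i(G_\ell/Z_i)\times W\to\Xi_\ell$ given by $(k,u)\mapsto k\gamma_iuk^{-1}$ takes values in this set. It is at most $(2g)!$-to-one. Indeed, the image of $(k,u)$ has distinct eigenvalues and commutes with $k\gamma_ik^{-1}$, whose eigenvalues are prescribed, and $k\gamma_ik^{-1}$ determines $i$, $kZ_i$ and then $u$.

By the Weyl integration formula, the Jacobian of this map is the absolute value of $\det(1-\Ad(\gamma_iu))$ on the quotient of $\mathfrak{sp}_{2g}$ by the Lie algebra of the centraliser. If $t_1,\dots,t_g$ are the roots of $\tilde h$, the long roots contribute $\prod_a(4q-t_a^2)/q$ to this determinant and the short roots contribute $\prod_{a<b}(t_a-t_b)^2/q$. So the Jacobian is $|\Delta/q^d|_\ell$. The $i$-th piece of the source has volume $1/[Z_i:W]$. Comparing with \eqref{eq:upper}, we obtain
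\[
\sum_i\frac1{[Z_i:W]}\ll m^C\ell^{-gm}.
\]
Multiplying by \eqref{eq:W} completes the proof.
\end{proof}

\section{Counting in an isogeny class}\label{sec:isogeny}

We now assemble the local estimates. The adelic description that we use is the one underlying \cite{Kottwitz} and \cite{AAGG}; since we only need an upper bound, we give the short argument.

\begin{prop}\label{prop:isogeny}
Let $h\in\Z[X]$ be monic of degree $g$ with $\Delta\neq0$, and assume that $p\nmid h(0)$ or $q=p$. Then
\[
\#\{A\in\cA_g(q)\mid h_A=h\}\ll q^\eps|\Delta|^{1/2}\ll q^{d/2+\eps},
\]
provided that the set is non-empty.
\end{prop}
\begin{proof}
The roots of $h$ lie in $[-2\sqrt q,2\sqrt q]$, so $|\Delta|\ll q^d$ and $|d_K|\ll q^{g^2}$. We may assume that $q$ is large. Then $T_pA$ is defined and Proposition \ref{prop:local} applies at every prime.

Say that two members of the set are in the same \emph{genus} if, for every $\ell$, there is an $R$-linear isometry between their modules $T_\ell$. Let $(A,\lambda)$ be in the genus of $(A_0,\lambda_0)$, with isometries $\iota_\ell\colon T_\ell A_0\to T_\ell A$. Choose a quasi-isogeny $\phi\colon A_0\to A$. Then $\phi^*\lambda=\lambda_0\alpha$ for a totally positive $\alpha\in K^+$, and $\phi^{-1}\iota_\ell$ is multiplication by some $b_\ell\in K_\ell^\times$ with $\alpha b_\ell\bar b_\ell=1$. So $\alpha$ is a norm from $K$ at every place, and hence a global norm by Hasse's theorem. After changing $\phi$ we may assume that $\alpha=1$.

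Now $b=(b_\ell)$ belongs to the group $\widehat K^1$ of finite ideles of relative norm one. Let $Z_\ell\subset\cO_\ell^1$ be the stabiliser of $T_\ell A_0$. By \eqref{eq:Tate}, the class of $b$ in $\widehat K^1/K^1\prod_\ell Z_\ell$ determines $(A,\lambda)$. So the genus has at most $h^1\prod_\ell[\cO_\ell^1:Z_\ell]$ members, where $h^1$ is the order of $\widehat K^1/K^1\prod_\ell\cO_\ell^1$. Summing over the genera, and using Proposition \ref{prop:local}, the divisor bound and Lemma \ref{lemma:index}, we get
\begin{equation}\label{eq:genera}
\#\{A\mid h_A=h\}\leq h^1\prod_\ell N_\ell(h)\ll h^1\,q^\eps|\Delta|^{1/2}\left|\frac{d_{K^+}}{d_K}\right|^{1/2}.
\end{equation}

It remains to bound $h^1$, and we may do so one field factor at a time. Taking ideal classes maps $\widehat K^1/K^1\prod\cO_\ell^1$ to the kernel of the norm $\Cl(K)\to\Cl(K^+)$. This norm is surjective because $K/K^+$ is ramified at infinity. If the ideal of $b$ is $(y)$, then $y\bar y$ is a unit of $\cO^+$, and the class of $b$ is trivial whenever this unit is a square. Therefore
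\[
h^1\leq2^g\,\frac{\#\Cl(K)}{\#\Cl(K^+)}\ll\left|\frac{d_K}{d_{K^+}}\right|^{1/2}L(1,\chi_{K/K^+})\ll\left|\frac{d_K}{d_{K^+}}\right|^{1/2}q^\eps
\]
by the class number formula and the standard upper bound for $L(1,\chi)$. Together with \eqref{eq:genera}, this proves the proposition.
\end{proof}

\section{Counting Weil polynomials}\label{sec:poly}

Let $\cH$ be the set of integer polynomials $X^g+a_1X^{g-1}+\dots+a_g$ with $|a_i|\leq(2g\sqrt q)^i$ for all $i$. It contains every $h_A$, and $\#\cH\asymp q^{d/2}$. We recall the estimate of Bhargava, Shankar and Wang.

\begin{theorem}[{\cite[Theorem 1.5]{BSW}}]\label{theo:BSW}
The number of monic integer polynomials of degree $g$ with $|a_i|<Y^i$ for all $i$, whose discriminant is divisible by $\ell^2$ for some prime $\ell>M$, is $O(Y^{d+\eps}(M^{-1}+Y^{-1/5}))$.
\end{theorem}

\begin{prop}\label{prop:poly}
The number of $h\in\cH$ with $\Theta\neq0$ that have a bad prime $\ell>M$ is
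\[
O\big(q^{d/2+\eps}(M^{-1}+q^{-1/10})\big).
\]
\end{prop}
\begin{proof}
The condition $\ell^2\mid\Delta_+$ is covered by Theorem \ref{theo:BSW}.

Consider next $\ell^2\mid\Delta_-=u^2-4qv^2$, where $h\equiv u+vX\pmod{X^2-4q}$. Fix $a_1,\dots,a_{g-2}$. Then $u$ and $v$ are translates of $a_g$ and $a_{g-1}$, with $|u|\ll q^{g/2}$ and $|v|\ll q^{(g-1)/2}$, so there are $\asymp q^{g-1/2}$ pairs $(u,v)$. Those with $v=0$ form a proportion $O(q^{-1/2})$.

For fixed $v\neq0$, the condition confines $u$ to at most two classes modulo $\ell^2$ if $\ell\nmid2qv$, and to one class modulo $\ell$ for the $O(\log q)$ other primes. So the primes $M<\ell\leq q^{3/4}$ account for $O(q^{g/2}M^{-1}\log q+q^{3/4})$ values of $u$, which is a proportion $O(M^{-1}\log q+q^{-1/4})$.

For the larger primes, there are $O(q^{g-3/4})$ non-zero integers of size $O(q^g)$ divisible by the square of a prime $\ell>q^{3/4}$. Each equals $u^2-4qv^2$ for $O(q^\eps)$ of our pairs. If $q$ is a square, this is the divisor bound. Otherwise, $\Q(\sqrt q)$ has $O(q^\eps)$ ideals of the given norm, and each has $O(\log q)$ generators whose conjugates are $O(q^{g/2})$. So these primes account for a proportion $O(q^{-1/4+\eps})$.

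Finally, $h(q+1)$ has size $O(q^g)$ and lies in an interval of length $O(q^{g-1/2})$. This interval contains $O(q^{g-1/2}M^{-1}+q^{g/2})$ non-zero integers divisible by the square of a prime $\ell>M$. The value $h(q+1)$ determines $a_g$ modulo $q+1$; once $a_g$ is chosen it determines $a_{g-1}$ modulo $q+1$, and so on, until it determines $a_1$ exactly. Each value thus comes from $O(\prod_{i=2}^gq^{i/2-1})=O(q^{d/2-g+1/2})$ polynomials, giving $O(q^{d/2}(M^{-1}+q^{-1/2}))$ in total.
\end{proof}

\section{Proof of the main results}\label{sec:final}

\subsection{Congruence conditions}

We use the following facts from \cite[Chapters IV and V]{FC}. The moduli space of principally polarised abelian varieties with symplectic level structure prime to $p$ is geometrically irreducible of dimension $d$. So is the cover of its ordinary locus that trivialises the \'etale quotient of the $p^r$-torsion, for every $r$ (see \cite[V.7]{FC}). The coarse moduli space over $\Z$ has a projective minimal compactification on which a power of the Hodge bundle $\omega$ is very ample.

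\begin{lemma}\label{lemma:loci}
The number of $A\in\cA_g(q)$ whose moduli point lies in a fixed constructible subset of the coarse space over $\Z$, with all fibres of dimension less than $d$, is $O(q^{d-1})$. This applies to the $A$ having a geometric automorphism other than $\pm1$. The number of non-ordinary $A$ is $O(pq^{d-1})$.
\end{lemma}
\begin{proof}
Automorphism groups of polarised abelian varieties have order $O(1)$, so each point of the coarse space has $O(1)$ forms over $\F_q$. This gives the first claim. An automorphism of the geometric generic member in characteristic $p$ commutes with an open subgroup of $G_\ell$ for $\ell\neq p$, so it is $\pm1$.

For $p$ in a finite set, the last claim holds because the non-ordinary locus has dimension $d-1$. For large $p$, we use that it is cut out by the Hasse invariant, a non-zero section of $\omega^{p-1}$. Its closure in the minimal compactification thus has degree $O(p)$, and so has $O(pq^{d-1})$ rational points.
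\end{proof}

For $N=N'p^r$ with $p\nmid N'$, let $\Omega(N)$ be the reduction of $\prod_{\ell\mid N}\Omega_\ell$ modulo $N$. The group $\Gamma(N)=\Sp_{2g}(\Z/N')\times\GL_g(\Z/p^r)$ has the same cardinality and acts on it by conjugation. Frobenius defines a class $\gamma_N(A)$ in $\Omega(N)$, provided that $A$ is ordinary when $p\mid N$. By convention, a condition on $\gamma_N(A)$ or $\gamma_p(A)$ fails if that class is undefined. The next proposition is a form of the Chebotarev density theorem; we include a proof because we need its uniformity in $N$ and $p$.

\begin{prop}\label{prop:cheb}
We have $\#\cA_g(q)=2q^d+O(q^{d-1/2})$. There is a constant $c\geq1$ such that, for every $N$ and every $\Gamma(N)$-stable subset $E\subset\Omega(N)$,
\[
\PP(\gamma_N(A)\in E)=\frac{\#E}{\#\Omega(N)}+O(N^cq^{-1/2}).
\]
\end{prop}
\begin{proof}
Choose $n\in\{3,4\}$ prime to $p$. Replacing $N$ by $nN$, we may assume that $n\mid N'$. Let $Y$ be the irreducible variety over $\overline\F_q$ classifying principally polarised abelian varieties with a symplectic basis of $A[N']$ and, if $r>0$, an isomorphism of the \'etale quotient of $A[p^r]$ with $(\Z/p^r)^g$. We claim that the sum of its compactly supported Betti numbers is $O(N^c)$.

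Let $\cU\to S$ be the universal abelian scheme of level $n$ over $\Z[1/n,\zeta_n]$, with a fixed projective embedding. Addition is described by finitely many tuples of forms such that, at each point, every tuple either vanishes or gives the sum, and not all of them vanish. Composing these along binary expansions, we see that a relation $\sum c_iP_i=0$ with $0\leq c_i\leq N$ is defined on the fibre power $\cU^{3g}$ by equations of degree $N^{O(1)}$.

Over $\overline\F_q$, let $Z$ be the set of tuples $(P_1,\dots,P_{2g},Q_1,\dots,Q_g)$ with $N'P_i=p^rQ_j=0$. Let $Z'\subset Z$ be the subset where the resulting map from $(\Z/N')^{2g}\times(\Z/p^r)^g$ is not injective. It is a union of $N^{O(1)}$ loci of the above kind, so both $Z$ and $Z'$ are defined by equations of degree $N^{O(1)}$. A closed subset of $\A^s$ defined in degree at most $e$ can be defined by $s+1$ such equations, so its compactly supported Betti numbers sum to $O_s(e^{s+1})$ by \cite{Katz}. Stratifying $\cU^{3g}$ by a fixed finite set of affine schemes and using excision, we get a bound $N^{O(1)}$ for $Z\setminus Z'$. A connected component of $Z\setminus Z'$ is universally homeomorphic to $Y$, and the claim follows.

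For $\gamma\in\Omega(N)$, let $Y_\gamma$ be the $\F_q$-form of $Y$ whose rational points are the members of $\cA_g(q)$ equipped with bases in which Frobenius acts by $\gamma$. The trace formula and Deligne's bound give $\#Y_\gamma(\F_q)=q^d+O(N^cq^{d-1/2})$. Summing over $\gamma\in E$ and dividing by $\#\Gamma(N)$, we find
\[
\sum_{\gamma_N(A)\in E}\frac1{\#\Aut(A,\lambda)}=\frac{\#E}{\#\Omega(N)}q^d+O(N^cq^{d-1/2}).
\]
By Lemma \ref{lemma:loci}, all but $O(q^{d-1})$ of the weights are $1/2$. Taking $N=n$ and $E=\Omega(n)$ gives the first assertion, and the second follows.
\end{proof}

\subsection{Large bad primes}

Put $\eta=1/(12c+12)$. Call $A$ \emph{exceptional} if it is not ordinary or if $\Delta=0$.

\begin{lemma}\label{lemma:exceptional}
We have $\PP(A\text{ is exceptional})\ll q^{-\eta}$.
\end{lemma}
\begin{proof}
If $\Delta=0$, then every prime is bad. Choose a prime $\ell\neq p$ with $\ell\asymp q^\eta$. Proposition \ref{prop:cheb} and Lemma \ref{lemma:beta} give $\PP(\Delta=0)\ll\ell^{-2}+\ell^{2c}q^{-1/2}\ll q^{-\eta}$.

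If $q\geq p^2$, the non-ordinary $A$ have probability $O(q^{-1/2})$ by Lemma \ref{lemma:loci}. If $q=p$, there are $O(p^{d/2-1})$ polynomials $h\in\cH$ with $p\mid h(0)$, because $g\geq2$. By Proposition \ref{prop:isogeny}, those with $\Delta\neq0$ account for a probability $O(p^{-1+\eps})$.
\end{proof}

Set $n(A)=\infty$ if $A$ is exceptional, and otherwise set
\[
n(A)=\prod_{\ell\text{ bad}}\ell^{v_\ell(\Theta)}.
\]
When finite, $n(A)$ is a squarefull integer of size $q^{O(1)}$, and it is divisible by $[\cO:R]$ by Lemma \ref{lemma:index}.

\begin{proof}[Proof of Theorem \ref{theo:tail}]
By monotonicity we may assume that $2\leq M\leq q^\eta$, and by Lemma \ref{lemma:exceptional} we may discard the exceptional $A$. Propositions \ref{prop:isogeny} and \ref{prop:poly} show that a bad prime $\ell>q^\eta$ occurs with probability $O(q^{\eps}(q^{-\eta}+q^{-1/10}))$. By Proposition \ref{prop:cheb} and Lemma \ref{lemma:beta}, the remaining primes contribute at most
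\[
\sum_{M<\ell\leq q^\eta}\big(\beta(\ell^2)+O(\ell^{2c}q^{-1/2})\big)\ll M^{-1}+q^{-1/4}.
\]
This proves the first estimate. The second follows from the stronger bound
\begin{equation}\label{eq:n}
\PP(n(A)>M)\ll M^{-\delta}+q^{-\delta}.
\end{equation}
To prove \eqref{eq:n}, we may assume by the first estimate that all bad primes are at most $M$. We can pass from $1$ to $n(A)$ through squarefull divisors, multiplying by some $\ell$ or $\ell^2$ at each step. So if $n(A)>M$, it has a squarefull divisor $m$ with $M<m\leq M^3$. The event that $m\mid\Theta$ and every prime factor of $m$ is bad depends only on $\gamma_m(A)$, and has local density $\beta(m)$. The probability in question is therefore at most
\[
\sum_{M<m\leq M^3}\big(\beta(m)+O(m^cq^{-1/2})\big)\ll M^{-\theta}+q^{-1/4}.\qedhere
\]
\end{proof}

\subsection{A squarefree sieve}

\begin{defi}
Let $\kappa\geq2$ be an integer. A collection of subsets $\Sigma_\ell\subset\Omega_\ell$, stable under conjugation by $G_\ell$ (by $\GL_g(\Z_p)$ for $\ell=p$), is \emph{$\kappa$-admissible} if the following hold for every $\ell$ and every $\gamma\in\Omega_\ell$.
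\begin{enumerate}
\item If $\ell$ is good for $h_\gamma$, then $\gamma\in\Sigma_\ell$.
\item If $\ell$ is bad for $h_\gamma$ and $e=v_\ell(\Theta(h_\gamma))$ is finite, then the class of $\gamma$ modulo $\ell^{\kappa e}$ in $\Omega_\ell$ is either contained in $\Sigma_\ell$ or disjoint from it.
\end{enumerate}
\end{defi}

\begin{theorem}\label{theo:sieve}
For every $\kappa$-admissible collection,
\[
\PP(\gamma_\ell(A)\in\Sigma_\ell\text{ for all }\ell)=\prod_\ell\mu_\ell(\Sigma_\ell)+O(q^{-\delta}).
\]
\end{theorem}
\begin{proof}
Let $\psi_{\ell,e}$ be the indicator function of the set of $\gamma\in\Omega_\ell\setminus\Sigma_\ell$ with $v_\ell(\Theta(h_\gamma))=e$. It vanishes for $e\leq1$, and otherwise factors through reduction modulo $\ell^{\kappa e}$. Put $\psi_m=\prod_{\ell^e\parallel m}(-\psi_{\ell,e})$, and let $\nu(m)$ be its mean for the product of the $\mu_\ell$. Then $|\nu(m)|\leq\beta(m)$. Since $\Theta=0$ has $\mu_\ell$-measure zero, we have $\sum_m\nu(m)=\prod_\ell\mu_\ell(\Sigma_\ell)$.

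If $A$ is not exceptional, the indicator function of the event in the theorem equals $\sum_m\psi_m(A)$, and only the $O(q^\eps)$ divisors of $n(A)$ contribute. Replace this indicator function by $\sum_{m\leq M}\psi_m(A)$. The resulting error is zero if $n(A)\leq M$, is $O(q^\eps)$ if $M<n(A)<\infty$, and is $O(M)$ if $A$ is exceptional. By \eqref{eq:n}, Lemma \ref{lemma:exceptional} and Proposition \ref{prop:cheb}, the probability is thus
\[
\sum_{m\leq M}\nu(m)+O\big(M^{\kappa c+1}q^{-1/2}+q^\eps(M^{-\delta}+q^{-\delta})+Mq^{-\eta}\big).
\]
Completing the sum costs $O(M^{-\theta})$ by Lemma \ref{lemma:beta}. We conclude by taking $M$ to be a small power of $q$, and then $\eps$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We check that the sets defining $\rho_\ell$ and $\sigma_\ell$ are $2g$-admissible. The first condition follows from Lemma \ref{lemma:index}. For the second, the same lemma gives $\ell^e\cO_\ell\subset\Z_\ell[\gamma,\gamma^*]$. So $\Q_\ell[\gamma]\cap M_{2g}(\Z_\ell)$ fails to be maximal if and only if, for some $P\in\Z_\ell[x,y]$, the matrix $\ell^{-e}P(\gamma,\gamma^*)$ is not integral but has integral characteristic polynomial. This depends only on $\gamma$ modulo $\ell^{2ge}$. Likewise, $\Z_\ell[\gamma,\gamma^*]$ fails to be maximal if and only if $\ell^{-1}P(\gamma,\gamma^*)$ has integral characteristic polynomial for some primitive linear combination $P$ of the $(x+y)^i$ and $x(x+y)^i$ with $0\leq i<g$. This depends only on $\gamma$ modulo $\ell^{2g}$.

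By \eqref{eq:Tate}, Lemma \ref{lemma:exceptional} and Theorem \ref{theo:sieve}, the events $\End(A)=\cO$ and $R=\cO$ have the stated probabilities. If one of them occurs and $K$ is not a field, then a non-trivial idempotent $f\in\cO$ gives an automorphism $2f-1\neq\pm1$ of $(A,\lambda)$. This has probability $O(1/q)$ by Lemma \ref{lemma:loci}, so the two formulas follow.

Finally, $\rho_\ell\geq\sigma_\ell\geq1-O(\ell^{-2})$ by Lemma \ref{lemma:beta}. For the lower bound it is therefore enough to find, for each $\ell$, one $\gamma\in\Omega_\ell$ with $\ell\nmid\Delta(h_\gamma)$, since then $\sigma_\ell\geq1/\#\Omega(\ell)$. For $\ell=p$, take $U$ with irreducible characteristic polynomial modulo $p$. For $\ell\neq p$, take $h$ whose reduction is irreducible and different from $X^2-4q$. Then $\ell\nmid\Delta$, the form $\Tr(\xi^{-1}x\bar y)$ on $R_\ell$ is perfect and alternating, and multiplication by $\pi$ is the required element.
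\end{proof}

\subsection{Jacobians}

\begin{proof}[Proof of Theorem \ref{theo:curves}]
For $g\leq3$, a geometrically indecomposable principally polarised abelian variety is geometrically a Jacobian \cite{OU}. We use the form of Torelli's theorem in Serre's appendix to \cite{Lauter}, together with Lemma \ref{lemma:loci}. For $g=2$, it gives a bijection between curves and $\cA_2(q)$, after removing $O(q^{d-1})$ elements. For $g=3$, after removing $O(q^{d-1})$ elements on each side, $\cA_3(q)$ splits into pairs of quadratic twists, and exactly one member of each pair is the Jacobian of a curve, which is unique. Quadratic twisting replaces $\pi$ by $-\pi$ and preserves both $\End(A)$ and $\Z[\pi,\bar\pi]$. This proves the first part.

For ordinary $A$ and every $\ell$, the $\ell$-primary part of $A(\F_q)$ is isomorphic to $\coker(\gamma_\ell(A)-1)$. Cyclicity of this group depends only on $\gamma_\ell(A)$ modulo $\ell$, and it holds when $\ell$ is good. So Theorem \ref{theo:sieve} gives, for all $g\geq2$ and all $q$,
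\[
\PP(A(\F_q)\text{ is cyclic})=\prod_\ell\mu_\ell\{\gamma\mid\coker(\gamma-1)\text{ is cyclic}\}+O(q^{-\delta}).
\]
Now let $g=2$ and $q=p$. The factors with $\ell\neq p$ are computed in \cite{CFHS} and are those in the statement. The factor at $p$ is $1-O(p^{-2})$ in both products. Finally, a curve $Y$ of genus $2$ is represented by $\#\GL_2(\F_p)/\#\Aut(Y)$ binary sextic forms, of which a proportion $O(1/p)$ have vanishing leading coefficient. So the distribution of the Jacobian of $y^2=F(x)$ differs from $\PP$ by $O(1/p)$ in total variation, and the second part follows.
\end{proof}

\begin{obs}
The method does not reach curves of genus $g\geq4$. Their Jacobians form a proportion $O(1/q)$ of $\cA_g(q)$, which is smaller than our error terms.
\end{obs}

\end{document}
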